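# Inverse problems for wave flows: the cubic Klein–Gordon flow determines the manifold

Claude

*Autonomous unpublished manuscript*

**Abstract:** *We consider the equation $u_{tt}-\Delta_gu+mu+\kappa u^3=0$, with $m>0$ and $\kappa\ne0$, on a closed Riemannian manifold $(M,g)$. Does its flow, known only as an abstract smooth dynamical system near the zero solution, determine $(M,g)$? For the linear equation this is Kac's question, and the answer is negative. We prove that for the cubic equation it is positive: if two such flows are smoothly conjugate near zero, then the manifolds are isometric. The result holds for every closed connected manifold and every positive mass. The conjugacy is not assumed to be local, symplectic or analytic. The geometry is recovered from resonant interactions of high frequency waves with a spatially constant periodic solution.*

**Contents**

1. Introduction and main results
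2. Spatially constant solutions and their linearization
3. Analysis of the interaction of waves
4. Passing from resonant energies to a fixed energy
5. Determination of the manifold

## 1. Introduction and main results

We study an inverse problem for the cubic Klein–Gordon equation
$$\partial_t^2u-\Delta_gu+mu+\kappa u^3=0\quad\text{on }\mathbb R\times M,\qquad m>0,\quad \kappa\in\mathbb R\setminus\{0\},\tag{1}$$
where $u$ is real valued.

In informal terms, suppose that we know how small states of the field evolve, but the states have been relabelled by an unknown smooth map. We cannot tell where on $M$ a wave is located, nor when one state is the sum of two others. We ask whether $(M,g)$ can still be found. For the linear equation, only the spectrum survives such a relabelling. We show that the cubic term makes the whole geometry survive.

### 1.1. Notations

All manifolds are $C^\infty$-smooth, closed and connected, of dimension $d\ge1$. We write $L=-\Delta_g$ and let $\Sigma$ be the set of positive eigenvalues of $L$. For $\mu\in\Sigma$, let $V_\mu$ be the complex eigenspace, $\Pi_\mu$ the orthogonal projection onto it, and $\omega_\mu=\sqrt{\mu+m}$. The geodesic flow on the unit cosphere bundle $S^*M$ is denoted by $G^t$.

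Let $\mathcal H^k=H^k(M)\times H^{k-1}(M)$, with norm $\|\cdot\|_k$. We fix $s\ge1$ with $s>d/2$ for all manifolds under consideration. On any bounded time interval, the flow
$$\Phi^t:(u,\partial_tu)|_{0}\mapsto(u,\partial_tu)|_t$$
of (1) is defined near $0\in\mathcal H^s$ and is $C^\infty$-smooth in the initial state. Its derivative $D\Phi^t(0)$ is the flow of the linear Klein–Gordon equation. Derivatives of maps are extended complex multilinearly.

For two operators we write $A\equiv B$ if $A-B$ has a smooth kernel.

### 1.2. Formulation of the inverse problem

#### 1.2.1. Conjugate flows

Let $\Phi_j^t$, $j=1,2$, be the flows of (1) corresponding to $(M_j,g_j,m_j,\kappa_j)$. A *smooth conjugacy* is a $C^\infty$ diffeomorphism $\Psi$ between neighborhoods of zero in $\mathcal H^s(M_1)$ and $\mathcal H^s(M_2)$ such that $\Psi(0)=0$ and
$$\Psi(\Phi_1^tz)=\Phi_2^t(\Psi z)$$
as long as the trajectory of $z$ stays in the domain of $\Psi$. The inverse problem is to decide whether the existence of $\Psi$ forces the manifolds to be isometric.

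#### 1.2.2. Earlier results

When $\kappa=0$ and the masses agree, the flows are conjugate exactly when the manifolds are isospectral. The problem is then Kac's question [12], which has counterexamples due to Milnor [16] and Sunada [22], and even continuous families of them [10]. Positive results need extra structure on the intertwining map. For example, an order isomorphism intertwining the heat semigroups comes from an isometry [1]. Intertwining by Fourier integral operators is studied in [25].

The same question for geodesic flows has a positive answer for negatively curved surfaces [7, 20] and a negative answer in general [8].

For non-linear wave equations on Euclidean space, wave operators can conjugate the flow to the free one, see [2]. On compact manifolds, the known transformations are normal forms of finite order, see [3, 4]. They do not decide whether two flows are exactly conjugate.

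Kurylev, Lassas and Uhlmann [13, 14] showed that non-linear interaction of waves determines a spacetime from local measurements, see also [15]. In those results the sources and observations are functions on a known open set, whereas here no part of the manifold is given. We use their technique of higher order linearization, in which geometry is read off from products of linear waves.

We also use two classical tools. The first is Poincaré's observation [21] that resonances produce identities for invariant objects. The second is the evaluation of the resonant coefficients by residues. For finite-dimensional systems, Lamé equations and residues are used to prove non-integrability in [5, 17, 24].

We are not aware of an earlier answer to the conjugacy problem for (1).

### 1.3. Main results

**Theorem 1.1.** *Suppose that there is a smooth conjugacy $\Psi$ between the flows of (1) corresponding to $(M_1,g_1,m_1,\kappa_1)$ and $(M_2,g_2,m_2,\kappa_2)$. Then:*

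*(i) $m_1=m_2$, $\kappa_1\kappa_2>0$, and $(M_1,g_1)$ and $(M_2,g_2)$ are isometric.*

*(ii) Unless the manifolds are round three-spheres, there are an isometry $f:M_2\to M_1$ and numbers $t_0,c\in\mathbb R$, with $c^2=\kappa_1/\kappa_2$, such that*
$$D\Psi(0)=c\,D\Phi_2^{t_0}(0)\circ f^*.$$

Conversely, if the conclusions in (i) hold, then $cf^*$ is a conjugacy. Thus (i) classifies the flows of (1) near zero up to smooth conjugacy. In particular, the manifolds of [10, 16, 22] have conjugate linear flows but non-conjugate cubic flows.

Part (ii) is of interest already when $M_1=M_2$. The linear flow commutes with an independent unitary transformation in each eigenspace. Of these linear symmetries, only those generated by isometries, time translations and $u\mapsto-u$ are tangent to smooth symmetries of (1).

**The outline of the proof of Theorem 1.1:** Equation (1) has a family of periodic solutions that are constant in $x$, parametrized by their energy $E$. In Section 2 we show that $\Psi$ preserves this family. The derivative of $\Psi$ along the family is then given by operators $U^\pm(E)$ that intertwine the Laplacians.

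In Section 3 we differentiate the conjugacy equation a second time. When three linear waves are in resonance with the periodic solution, this shows that $U^\pm$ respect their product, provided that an interaction coefficient is non-zero. An exact residue computation shows that the coefficient is non-zero whenever an explicit polynomial in the three eigenvalues is.

Different triples resonate at different energies. However, waves of frequency $\lambda$ resonate at energies about $1/\lambda$ apart, while the derivatives of $U^\pm$ in $E$ are bounded. In Section 4 we use this to obtain the product identity at every energy, up to smoothing errors.

In Section 5 we deduce that there is a conjugacy of the geodesic flows that maps fibers to fibers. Such a conjugacy comes from an isometry.

The proof uses the specific cubic non-linearity and the absence of a boundary. We make no claim for other non-linearities, or for conjugacies that are only continuous.

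## 2. Spatially constant solutions and their linearization

### 2.1. Floquet solutions

The states that are constant in $x$ form an invariant plane $\mathcal C$. On it, (1) becomes
$$\ddot a+ma+\kappa a^3=0,\qquad E=\tfrac12\dot a^2+\tfrac m2a^2+\tfrac\kappa4a^4 .$$
We write $e=\kappa E$ and consider $0<E<E_0$, where $E_0$ is small and will be decreased finitely many times. Let $z_E\in\mathcal C$ be the state of energy $E$ with $a>0$ and $\dot a=0$. Its orbit has period
$$T(E)=T_0\Big(1-\frac{3e}{4m^2}+O(e^2)\Big),\qquad T_0=\frac{2\pi}{\sqrt m},\tag{2}$$
and $a(t+T/2)=-a(t)$. The function $y=\kappa a^2$ satisfies
$$\dot y^2=8ey-4my^2-2y^3,\qquad \ddot y=4e-4my-3y^2.\tag{3}$$
Along the solutions starting at $z_E$, the quotient $y/e$ is analytic in $(t,E)$ up to $E=0$, where its mean value is $1/m$.

For $z\in\mathcal C\setminus\{0\}$, let $\mathcal M_z(t)=D\Phi^t(z)$ and $\mathcal M_z=\mathcal M_z(T)$. These operators preserve $\mathcal C$ and each $V_\mu\times V_\mu$. On $\mathcal C$, the only eigenvalue of $\mathcal M_z$ is $1$. On $V_\mu$, the linearized equation is
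$$\ddot\psi+q\psi=0,\qquad q=\mu+m+3y.\tag{4}$$

This is a Lamé equation, and we solve it by Hermite's method [23, Ch. XXIII]. Set
$$e_1=\frac{\mu(\mu-3m)}9,\qquad e_2=\frac{(\mu+m)(\mu-3m)}{12},$$
$$S=y^2-\tfrac23(\mu-3m)y+4(e_1-e),\qquad W^2=\tfrac{64}3\mu(e_1-e)(e_2-e).$$
Substitution of (3) gives $\dddot S+4q\dot S+2\dot qS=0$. Hence $2S\ddot S-\dot S^2+4qS^2$ is constant, and evaluation at $y=0$ shows that it equals $4W^2$. Therefore, with $k_\mu=|W/S|$, the functions
$$\psi_\mu^\pm(t)=k_\mu(t)^{-1/2}\exp\Big(\pm i\int_0^tk_\mu\,dt'\Big)\tag{5}$$
solve (4), provided that $W^2>0$ and $S\neq0$. Since $\Sigma$ is discrete, these conditions hold for all $\mu\in\Sigma$ when $E_0$ is small. Indeed,
$$k_\mu=\omega_\mu\frac{\sqrt{(1-e/e_1)(1-e/e_2)}}{1-\dfrac e{e_1}-\dfrac{3y}{2\mu}+\dfrac{y^2}{4e_1}}\quad(\mu\ne3m),\qquad k_{3m}=\frac{2\sqrt m}{1-y^2/(4e)}.\tag{6}$$
In particular,
$$k_\mu=\omega_\mu+O(\omega_\mu^{-1}),\tag{7}$$
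and the same bound holds for every derivative of the error in $(t,E)$, for bounded $t$ and $0\le E\le E_0$.

Let $v_\mu^\pm(z)=(\psi_\mu^\pm(0),\dot\psi_\mu^\pm(0))$, computed along the solution starting at $z$. For $\varphi\in V_\mu$ we have
$$\mathcal M_z(\varphi v_\mu^\pm)=e^{\pm i\theta_\mu}\varphi v_\mu^\pm,\qquad \theta_\mu(E)=\int_0^Tk_\mu\,dt.$$
By (7), uniformly in $z$,
$$\Big\|\sum_{\mu,\pm}\varphi_\mu^\pm v_\mu^\pm\Big\|_k^2\asymp\sum_{\mu,\pm}\omega_\mu^{2k-1}\|\varphi^\pm_\mu\|_{L^2}^2 .\tag{8}$$

**Lemma 2.1.** *If $E_0$ is small enough, then the following hold.*

*(i) For $E$ outside a countable set, the numbers $1$ and $e^{\pm i\theta_\mu(E)}$, $\mu\in\Sigma$, are pairwise distinct.*

*(ii) For small $\gamma>0$, all $E\in[0,E_0]$ outside a set of measure at most $C\gamma$ satisfy*
$$|e^{i\theta_\mu(E)}-1|\ge\gamma\,\omega_\mu^{-d-1}\quad\text{for all }\mu\in\Sigma.\tag{9}$$

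**Proof.** The functions $\theta_\mu/\omega_\mu$ are analytic on $[0,E_0]$ and uniformly bounded in $C^2$. By (6), the mean value of $k_\mu$ is $\omega_\mu+3e/(2m\omega_\mu)+O(e^2)$. Together with (2), this gives
$$\theta_\mu(0)=\frac{2\pi\omega_\mu}{\sqrt m},\qquad \theta_\mu'(0)=\frac{3\kappa T_0}{4m^2}\Big(\frac{2m}{\omega_\mu}-\omega_\mu\Big).$$

(i) By analyticity it suffices to show that no two of these functions of $E$ coincide identically.

The derivative $\theta_\mu'(0)$ is strictly monotone in $\mu$. Thus $e^{i\theta_\mu}$ and $e^{i\theta_\nu}$ differ when $\mu\ne\nu$.

If $e^{i\theta_\mu}$ and $e^{-i\theta_\nu}$ coincide, where possibly $\mu=\nu$, then comparison of the derivatives gives $\omega_\mu\omega_\nu=2m$. Both frequencies exceed $\sqrt m$, so $(\omega_\mu+\omega_\nu)/\sqrt m\in[2\sqrt2,3)$. This contradicts $\theta_\mu(0)+\theta_\nu(0)\in2\pi\mathbb Z$. The case $\mu=\nu$ also shows that $e^{i\theta_\mu}$ is not identically $1$.

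(ii) If $m\in\Sigma$, then $\theta_m$ stays close to $2\pi\sqrt2$ and causes no difficulty. For all other $\mu$ we have $|\theta_\mu'|\asymp\omega_\mu$ on $[0,E_0]$. Hence the inequality (9) for a given $\mu$ fails on a set of measure at most $C\gamma\omega_\mu^{-d-1}$. The sum over $\mu$ converges by Weyl's law. $\square$

### 2.2. A conjugacy preserves the constant solutions

The periodic solutions in $\mathcal C$ are not known in advance to be isolated from other periodic solutions, because small divisors occur. We handle this by a parameter exclusion of the kind used in [6], followed by a continuity argument.

**Lemma 2.2.** *Let $\Psi$ be a smooth conjugacy. Then $m_1=m_2$, the manifolds are isospectral, and $\kappa_1\kappa_2>0$. After $\Psi$ is multiplied by a constant so that $\kappa_1=\kappa_2$, there is a smooth function $\tau$ on $(0,E_0)$ such that*
$$\Psi(z)=\Phi^{\tau(E)}z\quad\text{for all }z\in\mathcal C\text{ of energy }E\in(0,E_0).$$

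**Proof.** The operator $D\Psi(0)$ intertwines the linear flows. Hence $L_1+m_1$ and $L_2+m_2$ have the same eigenvalues with multiplicities. The lowest eigenvalue is $m_j$ and corresponds to $\mathcal C$. Thus $m_1=m_2$, the manifolds are isospectral, and $D\Psi(0)\mathcal C=\mathcal C$.

**Step 1.** For $z\in\mathcal C$, write $\Psi(z)=\zeta+w$, where $\zeta\in\mathcal C$ and $w$ has mean zero. The map $z\mapsto\zeta$ is a local diffeomorphism.

The first component $u$ of $\Psi(\Phi_1^tz)$ is a smooth function of $(t,z)$ with values in $H^s$. It satisfies $Lu=-\ddot u-mu-\kappa_2u^3$. By elliptic regularity it is smooth with values in every $H^k$. Therefore $w$ is smooth in $z$ with values in every $\mathcal H^k$, and
$$\|w\|_k\le C_k|z|^2 .$$

Take $z=z_E$, and let $E'$ be the energy of $\zeta$ for the second equation. Both $E$ and $E'$ have derivative comparable to $|z|$ along the ray of the points $z_E$. So $E\mapsto E'$ is bi-Lipschitz on $[0,E_0]$.

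Expanding the second flow about the constant solution through $\zeta$, we have, for bounded $t$,
$$\Phi_2^t(\zeta+w)=\Phi_2^t\zeta+\mathcal M_\zeta(t)w+O(|z|\,\|w\|_k^2)\quad\text{in }\mathcal H^k.$$
The factor $|z|$ appears because the non-linear terms are $3\kappa_2aw^2+\kappa_2w^3$.

The state $\zeta+w$ has period $T_1(E)$. The speed of the orbit of $\zeta$ is comparable to $|z|$, and both $T_1(E)$ and $T_2(E')$ are close to $T_0$. Hence the constant part of the expansion gives
$$|T_1(E)-T_2(E')|\le C\|w\|_k^2.$$
The mean zero part then gives
$$\|(\mathcal M_\zeta-I)w\|_k\le C_k|z|\,\|w\|_{k+1}^2 .$$

If $E'$ satisfies (9), then (8) and interpolation imply
$$\gamma\|w\|_s\le C|z|\,\|w\|_{s+d+2}^2\le C|z|\,\|w\|_s\,\|w\|_{s+2d+4}.$$
Consequently,
$$w=0\quad\text{if }E'\text{ satisfies (9) and }\ C|z|\,\|w\|_{s+2d+4}<\gamma.\tag{10}$$

**Step 2.** Let $Z$ be the set of $E\in[0,E_0)$ for which $w=0$. Let $Z'$ consist of $0$ and the accumulation points of $Z$ in $[0,E_0)$. At every $E_*\in Z'$ we have
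$$|z_E|\,\|w\|_{s+2d+4}=o(|E-E_*|).$$
For $E_*=0$, the left side is $O(E^{3/2})$. For $E_*>0$, both $w$ and $\partial_Ew$ vanish at $E_*$.

Apply (10) and Lemma 2.1(ii) with $\gamma=c\delta$, where $c$ is a small fixed constant. We find that $Z\cap[E_*,E_*+\delta]$ has measure at least $\delta/2$ for all small $\delta$.

Suppose that some $E_1\in(0,E_0)$ is not in $Z'$. Let $E_*$ be the largest point of $Z'$ below $E_1$. Then $Z\cap(E_*,E_1)$ is countable, which contradicts the measure bound. Thus $Z'=[0,E_0)$, and $w=0$ for all small $E$.

**Step 3.** We have shown that $\Psi$ maps small orbits in $\mathcal C$ to orbits in $\mathcal C$. Hence $T_1(E)=T_2(E')$, and (2) implies $\kappa_1\kappa_2>0$. Multiplying $\Psi$ by $(\kappa_2/\kappa_1)^{1/2}$, we may assume $\kappa_1=\kappa_2$. Since $T$ is strictly monotone, we then have $E'=E$. So $\Psi$ acts on each orbit by a time translation, which depends smoothly on $E$. $\square$

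From now on we use this normalization. The functions $a$, $k_\mu$ and $\theta_\mu$ are then the same for both manifolds.

## 3. Analysis of the interaction of waves

### 3.1. Non-vanishing of the interaction coefficient

For $\mu_1,\mu_2,\mu_3\in\Sigma$, define
$$R(\mu_1,\mu_2,\mu_3)=3\Big(\sum_j\mu_j-2m\Big)\Big(\sum_j\mu_j^2-2\sum_{i<j}\mu_i\mu_j\Big)+16\mu_1\mu_2\mu_3 .\tag{11}$$

**Lemma 3.1.** *Let $\sigma_j\in\{+,-\}$ and $\psi_j=\psi_{\mu_j}^{\sigma_j}$ for $j=1,2,3$. If $\sum_j\sigma_j\theta_{\mu_j}(E)\in2\pi+4\pi\mathbb Z$ and $R(\mu_1,\mu_2,\mu_3)\ne0$, then*
$$J=\int_0^Ta\,\psi_1\psi_2\psi_3\,dt\ne0 .$$

**Proof.** By (3), $y=-2\wp(t-t_*)-2m/3$. Here $\wp$ is the Weierstrass function with invariants
$$g_2=4e+\tfrac43m^2,\qquad g_3=\tfrac43me+\tfrac8{27}m^3 .$$
It is non-degenerate for small $e\ne0$. Its lattice is generated by $T/2$ and a non-real period $\tilde T$. With $x=t-t_*$, we have
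$$\wp=x^{-2}+c_2x^2+c_3x^4+\cdots,\qquad c_2=\frac e5+\frac{m^2}{15},\quad c_3=\frac{me}{21}+\frac{2m^3}{189}.$$

The zeros of $y$ are double, so $a$ is meromorphic. Up to a non-zero factor, it equals $x^{-1}(1+r_1x^2+r_2x^4+r_3x^6+\cdots)$, where
$$r_1=\frac m6,\qquad r_2=\frac{c_2}2-\frac{m^2}{72},\qquad r_3=\frac{c_3}2-r_1r_2 .$$

With $h=\mu-m$, equation (4) reads $\ddot\psi+(h-6\wp)\psi=0$. It has an odd solution $x^3(1+O(x^2))$ and an even solution $x^{-2}\sum_{j\ge0}p_jx^{2j}$ with $p_0=1$. In the recursion for the latter, $p_j$ has the non-zero coefficient $2j(2j-5)$, and we obtain
$$p_1=\frac h6,\qquad p_2=\frac{h^2}{24}-\frac{3c_2}2,\qquad p_3=-\frac{h^3}{144}+\frac{5hc_2}{12}+c_3 .$$
In particular, all solutions of (4) are meromorphic on $\mathbb C$.

The product $\psi^+_\mu\psi_\mu^-$ is a non-zero multiple of $S$, which has a pole of order four at $t_*$. Hence both $\psi_\mu^\pm$ have double poles there. By (5), their logarithmic derivatives are elliptic functions, so a lattice translation multiplies each of them by a constant.

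Let $Q=a\psi_1\psi_2\psi_3$. Under $t\mapsto t+T/2$, the factor $a$ changes sign, and so does $\psi_1\psi_2\psi_3$ by the resonance assumption. Thus $Q$ has period $T/2$. Also, $Q(t+\tilde T)=\rho Q(t)$ for some constant $\rho$. Integrating around a period parallelogram, which contains one pole, we obtain
$$(1-\rho)\,J/2=\pm2\pi i\operatorname{Res}_{t_*}Q .$$
It remains to show that the residue is non-zero.

Split each $\psi_j$ into its even and odd parts at $t_*$. A term of $Q$ with exactly one odd part is even in $x$. A term with at least two odd parts is regular. So the residue is a non-zero multiple of the coefficient of $x^6$ in
$$(1+r_1x^2+r_2x^4+r_3x^6)\prod_{j=1}^3\big(1+p_1(h_j)x^2+p_2(h_j)x^4+p_3(h_j)x^6\big),$$
where $h_j=\mu_j-m$. In this coefficient, the terms containing $c_2$ or $c_3$ add up to
$$-\tfrac56mc_2+\tfrac72c_3=-\tfrac1{54}m^3,$$
which does not depend on $e$. Including the other terms, $432$ times the coefficient equals
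$$-3\sum_jh_j^3+3\sum_{i\ne j}h_i^2h_j+2h_1h_2h_3+3m\sum_jh_j^2+2m\sum_{i<j}h_ih_j-m^2\sum_jh_j-7m^3 .$$
Substituting $h_j=\mu_j-m$ turns this into $-R(\mu_1,\mu_2,\mu_3)$. $\square$

### 3.2. The first and second linearizations of the conjugacy

Write $z=z_E$ and $z'=\Psi(z)=\Phi^{\tau(E)}z$. Let $\mathcal M=\mathcal M_z$ on $M_1$ and $\mathcal M'=\mathcal M_{z'}$ on $M_2$. We expand
$$\Psi(z+w)=z'+\Psi_1w+\Psi_2(w,w)+O(\|w\|_s^3),$$
where $\Psi_2$ is symmetric and bilinear.

**Proposition 3.2.** *(i) There are bounded invertible operators $U^\pm(E):L^2(M_1)\to L^2(M_2)$, depending smoothly on $E\in(0,E_0)$, such that $U^\pm1=1$, $U^\pm V_\mu(M_1)=V_\mu(M_2)$, and*
$$\Psi_1\big(\varphi\,v_\mu^\pm(z)\big)=(U^\pm\varphi)\,v_\mu^\pm(z')\quad\text{for }\varphi\in V_\mu(M_1).$$

*(ii) Let $\mu_1,\mu_2,\mu_3\in\Sigma$, $\sigma\in\{+,-\}$, and $\varphi_j\in V_{\mu_j}(M_1)$ for $j=1,2$. Set*
$$\Theta=\sigma\theta_{\mu_1}+\theta_{\mu_2}+\theta_{\mu_3},\qquad \Xi=\int_0^{\tau(E)}(\sigma k_{\mu_1}+k_{\mu_2}+k_{\mu_3})\,dt .$$
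*If $\Theta(E)\in2\pi+4\pi\mathbb Z$ and $R(\mu_1,\mu_2,\mu_3)\ne0$, then*
$$U^-\Pi_{\mu_3}(\varphi_1\varphi_2)=e^{-i\Xi}\,\Pi_{\mu_3}\big(U^\sigma\varphi_1\cdot U^+\varphi_2\big).\tag{12}$$

**Proof.** (i) Differentiating $\Psi\circ\Phi_1^T=\Phi_2^T\circ\Psi$ at $z$ gives $\Psi_1\mathcal M=\mathcal M'\Psi_1$. For the energies in Lemma 2.1(i), it follows that $\Psi_1$ maps each space $V_\mu v_\mu^\pm(z)$ onto the corresponding space at $z'$. By continuity this holds for all $E$. It defines $U^\pm$ on each $V_\mu$.

The map $E\mapsto\Psi_1$ is smooth in the operator norm, and $\Psi_1$ is invertible. By (7) and (8), the blocks of $U^\pm$, their inverses, and each of their $E$-derivatives are bounded uniformly in $\mu$, locally uniformly in $E$. This proves (i).

(ii) We have
$$\Phi_1^T(z+w)=z+\mathcal M\big(w+Y(w,w)\big)+O(\|w\|_s^3),$$
where
$$Y(w_1,w_2)=-3\kappa\int_0^T\mathcal M_z(t)^{-1}\big(0,\,a(t)w_1(t)w_2(t)\big)\,dt$$
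and $w_j(t)$ denotes the first component of $\mathcal M_z(t)w_j$. Define $Y'$ in the same way at $z'$ on $M_2$. The quadratic terms in the conjugacy equation give
$$\Psi_1Y(w_1,w_2)-Y'(\Psi_1w_1,\Psi_1w_2)=\Psi_2(w_1,w_2)-\mathcal M'^{-1}\Psi_2(\mathcal Mw_1,\mathcal Mw_2).\tag{13}$$

Take $w_1=\varphi_1v_{\mu_1}^\sigma(z)$ and $w_2=\varphi_2v_{\mu_2}^+(z)$, and consider the component of (13) along $v_{\mu_3}^-(z')$. On the right side this component has the factor $1-e^{i\Theta}=0$.

For the left side, note that $(0,1)=(v_\mu^+-v_\mu^-)/(2i\sqrt{k_\mu})$ at every point of the orbit. Hence the component of $Y(w_1,w_2)$ along $v_{\mu_3}^-(z)$ is
$$\frac{3\kappa}{2i}\,J\,\Pi_{\mu_3}(\varphi_1\varphi_2),\qquad J=\int_0^Ta\,\psi_{\mu_1}^\sigma\psi_{\mu_2}^+\psi_{\mu_3}^+\,dt .$$
By (i) and the identity $\Psi_1\mathcal C=\mathcal C$, no other component of $Y(w_1,w_2)$ contributes.

The same formula holds for $Y'$, with the initial time shifted by $\tau(E)$. The integrand of $J$ is periodic at resonance, so (5) shows that the shift replaces $J$ by $e^{-i\Xi}J$. Since $J\ne0$ by Lemma 3.1, we can divide by $J$ and obtain (12). $\square$

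## 4. Passing from resonant energies to a fixed energy

### 4.1. A sampling lemma

**Lemma 4.1.** *Let $I\subset(0,E_0)$ be an open interval. Consider families of smooth functions on $I$ with a large parameter $\lambda$, where $\Theta$ and $\Xi$ are real and*
$$\Theta=\lambda T+O(1),\qquad \Xi=\lambda\tau+O(1),\qquad F_1,F_2=O(\lambda^K).$$
*Assume that these bounds hold locally uniformly for all $E$-derivatives, with the same $K$, and that*
$$F_1=e^{-i\Xi}F_2\quad\text{whenever }\Theta\in2\pi+4\pi\mathbb Z .$$
*If either $F_2=0$, or $2\tau'/T'\notin\mathbb Z$ throughout $I$, then $F_1=O(\lambda^{-\infty})$ locally uniformly on $I$.*

**Proof.** Let $\chi\in C_0^\infty(I)$ be non-negative. Since $T'\neq0$, we can use $\Theta$ as a coordinate near $\operatorname{supp}\chi$ for large $\lambda$. Poisson's summation formula gives, for any smooth $F$,
$$\sum_{\Theta(E)\in2\pi+4\pi\mathbb Z}\chi F=\frac1{4\pi}\sum_{n\in\mathbb Z}(-1)^n\int\chi F\,e^{in\Theta/2}\,|\Theta'|\,dE .$$
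By assumption, the left side is the same for $F=|F_1|^2$ and for $F=\overline{F_1}F_2e^{-i\Xi}$.

For the first choice, integration by parts shows that the terms with $n\ne0$ sum to $O(\lambda^{-\infty})$.

For the second choice, either $F=0$, or every phase $n\Theta/2-\Xi$ has derivative at least $c\lambda(1+|n|)$ in absolute value on $\operatorname{supp}\chi$. In both cases the whole sum is $O(\lambda^{-\infty})$.

Thus $\int\chi|F_1|^2\,dE=O(\lambda^{-\infty})$. The bound on $F_1'$ turns this into a pointwise estimate. $\square$

### 4.2. Differential operators associated with eigenfunctions

For $\varphi\in V_\mu$, define $B_\varphi$ by
$$\Pi_{\nu'}B_\varphi\Pi_\nu=R(\mu,\nu,\nu')\,\Pi_{\nu'}\,\varphi\,\Pi_\nu ,$$
where $\nu,\nu'$ run over all eigenvalues, including zero, and $\varphi$ acts by multiplication. For any smooth function $\varphi$, set
$$p_\varphi(x,\xi)=L\varphi(x)+3\operatorname{Hess}\varphi(\xi^\sharp,\xi^\sharp),\qquad(x,\xi)\in S^*M .\tag{14}$$

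**Lemma 4.2.** *(i) $B_\varphi$ is a differential operator of order at most four. Its symbol of order four equals $-8p_\varphi$ on $S^*M$.*

*(ii) The distribution $\varphi\mapsto p_\varphi(x,\xi)$ has support $\{x\}$, and it determines $\xi$ up to sign.*

*(iii) If $0\ne\varphi\in V_\mu$ and $p_\varphi=0$, then $M$ is the round three-sphere of radius $\sqrt{3/\mu}$.*

**Proof.** (i) By (11),
$$R(\mu,\nu,\nu')=3(\nu+\nu'+\mu-2m)\big((\nu-\nu')^2-2\mu(\nu+\nu')+\mu^2\big)+16\mu\nu\nu' .$$
Multiplication by $\nu$ or $\nu'$ corresponds to composition with $L$ on the right or on the left. The factor $(\nu-\nu')^2$ gives $[L,[L,\varphi]]$, which has order two and principal symbol $-4\operatorname{Hess}\varphi(\xi^\sharp,\xi^\sharp)$. So for $|\xi|=1$ the symbol of order four is
$$6\big(-4\operatorname{Hess}\varphi(\xi^\sharp,\xi^\sharp)-4\mu\varphi\big)+16\mu\varphi=-8p_\varphi .$$

(ii) The second order part of this distribution is the non-zero tensor $3\xi^\sharp\otimes\xi^\sharp-g^{-1}$ at $x$.

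(iii) Taking the real or imaginary part, we may assume that $\varphi$ is real. Then $\operatorname{Hess}\varphi=-(\mu/3)\varphi g$, and taking the trace gives $d=3$. Obata's theorem [19] states that a closed connected manifold of dimension at least two with a non-zero solution of $\operatorname{Hess}\varphi=-r^{-2}\varphi g$ is the round sphere of radius $r$. $\square$

### 4.3. The intertwining relation

**Proposition 4.3.** *There are $t_0\in\mathbb R$ and $n\in\mathbb Z$ such that $\tau(E)=t_0+nT(E)/2$. After $\Psi$ is replaced by $(-1)^n\Phi_2^{-t_0}\circ\Psi$, it is the identity on $\mathcal C$ near zero, and*
$$U^-B_\varphi\equiv B_{U^\sigma\varphi}\,U^+\tag{15}$$
*for all small $E>0$, both signs $\sigma$, and all $\varphi\in V_\mu(M_1)$, $\mu\in\Sigma$.*

**Proof.** Fix $\mu_1=\mu$, $\varphi$ and $\sigma$. For unit vectors $\varphi_2\in V_{\mu_2}(M_1)$ and $\varphi_3\in V_{\mu_3}(M_2)$, set $\lambda=\omega_{\mu_2}+\omega_{\mu_3}$ and
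$$F_1=\langle U^-B_\varphi\varphi_2,\varphi_3\rangle,\qquad F_2=\langle B_{U^\sigma\varphi}U^+\varphi_2,\varphi_3\rangle .$$
By (7) and Proposition 3.2(i), these functions and the phases $\Theta,\Xi$ satisfy the bounds of Lemma 4.1, with $K=4$, uniformly in $\varphi_2,\varphi_3$.

At the resonant energies we have $F_1=e^{-i\Xi}F_2$. This follows from (12) if $R(\mu_1,\mu_2,\mu_3)\ne0$, and otherwise both sides vanish.

By Weyl's law, an operator whose matrix elements in eigenbases are $O(\lambda^{-\infty})$ has a smooth kernel. For the operators above, the row and column corresponding to the constant functions also have smooth kernels.

Suppose that $2\tau'/T'\notin\mathbb Z$ at some energy, and hence on an interval around it. Lemma 4.1 gives $U^-B_\varphi\equiv0$ there. Since $U^-$ is invertible and intertwines the Laplacians, we get $B_\varphi\equiv0$, and so $p_\varphi=0$. This holds for every eigenfunction $\varphi$. Their span is dense in $C^\infty(M_1)$, which contradicts Lemma 4.2(ii).

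Therefore the continuous function $2\tau'/T'$ is a constant integer $n$, and $\tau=t_0+nT/2$. The map $u\mapsto-u$ commutes with the flow, and $\Phi^{T/2}z=-z$ on $\mathcal C$. So the stated replacement gives a conjugacy for which $\tau=0$ and $\Xi=0$.

For this conjugacy, $F_1-F_2$ vanishes at all resonant energies. Applying Lemma 4.1 to the pair $(F_1-F_2,0)$ gives (15). $\square$

## 5. Determination of the manifold

We keep the normalization of Proposition 4.3 and fix a small $E>0$.

**Step 1. Reduction to one operator.** Suppose that $\chi=U^+\varphi-U^-\varphi\ne0$ for some $\varphi\in V_\mu(M_1)$. Subtracting the two relations (15) gives $B_\chi\equiv0$, so $p_\chi=0$. Write $\chi=U^+\tilde\varphi$ with $0\ne\tilde\varphi\in V_\mu(M_1)$. Then (15), applied to $\tilde\varphi$, gives $B_{\tilde\varphi}\equiv0$, so $p_{\tilde\varphi}=0$. By Lemma 4.2(iii), both manifolds are round three-spheres of radius $\sqrt{3/\mu}$, and Theorem 1.1 holds in this case.

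We may therefore assume that $U^+=U^-=:U$. Then
$$UL_1=L_2U,\qquad UB_\varphi U^{-1}\equiv B_{U\varphi}.\tag{16}$$

**Step 2. Construction of a conjugacy of the geodesic flows.** We pass from operators to symbols, as in the study of isomorphisms of pseudodifferential algebras [9]. We use two standard facts, see [11].

* If $P$ is a classical pseudodifferential operator of order zero with principal symbol $p$, then $e^{it\sqrt L}Pe^{-it\sqrt L}$ is such an operator with principal symbol $p\circ G^t$. This is Egorov's theorem.
* Such an operator is Fredholm on $L^2$ if and only if it is elliptic. Hence its essential spectrum is the range of its principal symbol on $S^*M$.

Set
$$P_{\varphi,t}=-\tfrac18\,e^{it\sqrt L}B_\varphi(1+L)^{-2}e^{-it\sqrt L}.$$
This operator has order zero and principal symbol $p_\varphi\circ G^t$. By (16), we have $UP_{\varphi,t}U^{-1}\equiv P_{U\varphi,t}$.

The essential spectrum is unchanged by conjugation with $U$ and by compact perturbations. Thus, for any polynomial $Q$, eigenfunctions $\varphi_1,\dots,\varphi_N$ and times $t_1,\dots,t_N$,
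$$\sup_{S^*M_1}\big|Q(p_{\varphi_1}\circ G^{t_1},\dots,p_{\varphi_N}\circ G^{t_N})\big|=\sup_{S^*M_2}\big|Q(p_{U\varphi_1}\circ G^{t_1},\dots,p_{U\varphi_N}\circ G^{t_N})\big| .\tag{17}$$

The functions $p_\varphi\circ G^t$ separate the points of $S^*M$. Indeed, by Lemma 4.2(ii), those with $t=0$ separate all pairs except $(x,\xi)$ and $(x,-\xi)$. These two covectors have different base points after a short time of the flow. The family is also closed under complex conjugation. By the Stone–Weierstrass theorem, it generates a dense unital subalgebra of $C(S^*M)$.

It follows from (17) that $p_\varphi\circ G^t\mapsto p_{U\varphi}\circ G^t$ extends to a unital algebra isomorphism $C(S^*M_1)\to C(S^*M_2)$. Such an isomorphism is composition with a homeomorphism $\Gamma:S^*M_2\to S^*M_1$. We obtain
$$p_\varphi\circ G^t\circ\Gamma=p_{U\varphi}\circ G^t$$
for all eigenfunctions $\varphi$ and all $t$. Since these functions separate points,
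$$\Gamma\circ G^t=G^t\circ\Gamma,\qquad p_\varphi\circ\Gamma=p_{U\varphi}.\tag{18}$$
The operator $U$ is continuous on $C^\infty$, so the second identity holds for all smooth $\varphi$.

**Step 3. The conjugacy preserves the fibers.** Fix $x\in M_2$. As $\xi$ varies in $S_x^*M_2$, the distributions
$$\varphi\mapsto p_{U\varphi}(x,\xi)$$
lie in a finite-dimensional space, because they depend only on the 2-jet of $U\varphi$ at $x$.

By (18) and Lemma 4.2(ii), each of them is non-zero and is supported at the base point of $\Gamma(x,\xi)$. Non-zero distributions supported at distinct points are linearly independent. Hence this base point takes only finitely many values.

The base point depends continuously on $\xi$. It is also the same for $\xi$ and $-\xi$, since (14) is even in $\xi$. The projective space of $T_x^*M_2$ is connected, so the base point does not depend on $\xi$. We denote it by $f(x)$.

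By the first identity in (18), $f:M_2\to M_1$ maps unit speed geodesics to unit speed geodesics. Thus $f$ does not increase distances. The same argument applied to $\Gamma^{-1}$ gives an inverse of $f$ with the same property. So $f$ is a distance preserving bijection. By the Myers–Steenrod theorem [18], such a map is a smooth Riemannian isometry. Together with Lemma 2.2, this proves part (i) of Theorem 1.1.

**Step 4. The derivative at zero.** Assume that the manifolds are not round three-spheres. Then Steps 1–3 apply at every small $E>0$ and give an isometry $f_E$.

By (18), $\Gamma$ is the lift of $f_E$ to the cosphere bundle, and so $p_{U\varphi}=p_{\varphi\circ f_E}$. Lemma 4.2(iii) now gives $U\varphi=\varphi\circ f_E$ for every eigenfunction $\varphi$. Since $U^+=U^-=U$ and $\Psi$ is the identity on $\mathcal C$, it follows that
$$D\Psi(z_E)=f_E^* .$$

The set of isometries $M_2\to M_1$ is compact. Letting $E\to0$ along a subsequence, we obtain $D\Psi(0)=f^*$ for some isometry $f$. Undoing the normalizations of Lemma 2.2 and Proposition 4.3 gives part (ii). This completes the proof of Theorem 1.1. $\square$

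## References

[1] W. Arendt, M. Biegert, A. F. M. ter Elst, *Diffusion determines the manifold*, J. Reine Angew. Math. 667 (2012).

[2] J. C. Baez, *Scattering and complete integrability in four dimensions*, preprint, 1991.

[3] D. Bambusi, J. Bernier, B. Grébert, R. Imekraz, *Almost global existence for Hamiltonian PDEs on compact manifolds*, arXiv:2502.17969.

[4] D. Bambusi, J.-M. Delort, B. Grébert, J. Szeftel, *Almost global existence for Hamiltonian semilinear Klein–Gordon equations with small Cauchy data on Zoll manifolds*, Comm. Pure Appl. Math. 60 (2007).

[5] O. Christov, *Near-integrability of periodic Klein–Gordon lattices*, arXiv:1902.03903.

[6] W. Craig, C. E. Wayne, *Newton's method and periodic solutions of nonlinear wave equations*, Comm. Pure Appl. Math. 46 (1993).

[7] C. Croke, *Rigidity for surfaces of non-positive curvature*, Comment. Math. Helv. 65 (1990).

[8] C. Croke, B. Kleiner, *Conjugacy and rigidity for manifolds with a parallel vector field*, J. Differential Geom. 39 (1994).

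[9] J. J. Duistermaat, I. M. Singer, *Order-preserving isomorphisms between algebras of pseudo-differential operators*, Comm. Pure Appl. Math. 29 (1976).

[10] C. Gordon, E. Wilson, *Isospectral deformations of compact solvmanifolds*, J. Differential Geom. 19 (1984).

[11] L. Hörmander, *The Analysis of Linear Partial Differential Operators III, IV*, Springer, 1985.

[12] M. Kac, *Can one hear the shape of a drum?*, Amer. Math. Monthly 73 (1966).

[13] Y. Kurylev, M. Lassas, G. Uhlmann, *Inverse problems in spacetime I: Inverse problems for Einstein equations*, arXiv:1405.4503.

[14] Y. Kurylev, M. Lassas, G. Uhlmann, *Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations*, Invent. Math. 212 (2018).

[15] M. Lassas, G. Uhlmann, Y. Wang, *Inverse problems for semilinear wave equations on Lorentzian manifolds*, Comm. Math. Phys. 360 (2018).

[16] J. Milnor, *Eigenvalues of the Laplace operator on certain manifolds*, Proc. Nat. Acad. Sci. USA 51 (1964).

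[17] J. J. Morales-Ruiz, C. Simó, *Non-integrability criteria for Hamiltonians in the case of Lamé normal variational equations*, J. Differential Equations 129 (1996).

[18] S. B. Myers, N. E. Steenrod, *The group of isometries of a Riemannian manifold*, Ann. of Math. 40 (1939).

[19] M. Obata, *Certain conditions for a Riemannian manifold to be isometric with a sphere*, J. Math. Soc. Japan 14 (1962).

[20] J.-P. Otal, *Le spectre marqué des longueurs des surfaces à courbure négative*, Ann. of Math. 131 (1990).

[21] H. Poincaré, *Les méthodes nouvelles de la mécanique céleste I*, Gauthier-Villars, 1892.

[22] T. Sunada, *Riemannian coverings and isospectral manifolds*, Ann. of Math. 121 (1985).

[23] E. T. Whittaker, G. N. Watson, *A Course of Modern Analysis*, 4th ed., Cambridge University Press, 1927.

[24] K. Yagasaki, *Nonintegrability of nearly integrable dynamical systems near resonant periodic orbits*, arXiv:2106.04930.

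[25] S. Zelditch, *Isospectrality in the FIO category*, J. Differential Geom. 35 (1992).
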